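\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\coker}{\operatorname{coker}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Weyl}{\mathbb{W}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\swrz}{\mathcal{S}}
\newcommand{\abs}[1]{\lvert#1\rvert}
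\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Global Rankin--Selberg integrals for products of Speh representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We evaluate the regularized integral of a product of any number of automorphic forms of Arthur type on $\GL_N$
against a mirabolic Eisenstein series, whenever Ginzburg's dimension equation holds.
The integral is either zero or Eulerian. The alternative, and the $L$-function which occurs,
are read off from the root system of a star-shaped graph.
For Speh representations we also allow other degenerate Eisenstein series, and obtain a family of integrals indexed by Dynkin diagrams.
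Type $A$ is the global identity predicted by Lapid and Mao. Types $D$ and $E$ involve triple product $L$-functions,
up to $\GL_2\times\GL_3\times\GL_5$.
We also compute the spherical function in the Shalika model and prove two local conjectures of Lapid and Mao.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The integral of two cusp forms on $\GL_n$ against a mirabolic Eisenstein series is the prototype of the Rankin--Selberg method
in higher rank \cite{JS,JPSS}. It unfolds to an integral of two Whittaker functions and represents $L(s,\pi\times\pi')$.
Lapid and Mao \cite{LM} extended the local half of this theory to the Speh representations $\Sp(\pi,m)$ of $\GL_{mn}$.
They also wrote down a global integral of two square-integrable forms against a degenerate Eisenstein series.
It diverges, and they argued heuristically that a regularization of it should unfold to their local integrals.

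We prove this, and we show that it is the first case of a much more general identity.
Let $F$ be a number field, $G=\GL_N$, and let $E(g,\Phi,s)$ be the degenerate Eisenstein series of type $(N-k,k)$ attached to
a Schwartz function $\Phi$ on $\Mat_{k,N}(\A)$. For automorphic forms $\varphi_i$ in representations $\Pi_i$ of $G(\A)$ we study
\begin{equation} \label{eq: period}
\Per(s)=\int^*_{\A^*G(F)\backslash G(\A)}\varphi_1(g)\cdots\varphi_r(g)E(g,\Phi,s)\,dg,
\end{equation}
regularized in the sense of Zydor \cite{Zyd}.

Take $(n_1,\dots,n_r)$ and $N_1$ from a column of the following table.
(The numbers $N_1$ are the orders of the finite subgroups of $\operatorname{SO}(3)$.)
\begin{equation} \label{eq: table}
\begin{array}{c|ccccc}
(n_1,\dots,n_r)&(n,n)&(2,2,n)&(2,3,3)&(2,3,4)&(2,3,5)\\ \hline
N_1&n&2n&12&24&60\\
\mathfrak g&A_{2n-1}&D_{n+2}&E_6&E_7&E_8
\end{array}\qquad(n\ge2)
\end{equation}
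Let $k\ge1$, $N=kN_1$ and $\Pi_i=\Sp(\pi_i,N/n_i)$, where $\pi_i$ is any unitary cuspidal representation of $\GL_{n_i}(\A)$.
We show that \eqref{eq: period} unfolds to an integral of $r$ degenerate Whittaker functions, and that
\begin{equation} \label{eq: ADE}
\Per(s)=c\,Z_S(s)\prod_{j\ge1}\prod_{a=0}^{jk-1}L^S(js-a,\pi_1\otimes\dots\otimes\pi_r,R_j).
\end{equation}
Here $c>0$ is a constant, $Z_S$ is an integral over the bad places which is not identically zero, and
$R_j$ is the $j$-th piece of the grading of $\mathfrak g$ by the central vertex. In particular, $R_1$ is the tensor product of
the standard representations. The first column gives the prediction of \cite[\S7]{LM}.
The last column gives an integral on $\GL_{60}$ whose first factor is the triple product $L$-function of $\GL_2\times\GL_3\times\GL_5$.

These integrals satisfy Ginzburg's dimension equation: the Gelfand--Kirillov dimensions of the factors add up to $N^2-1$.
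This equation is a well-known empirical guide to Eulerian integrals \cite{Gin1}.
For the mirabolic Eisenstein series ($k=1$) we prove that it is sufficient.
Let $r$ be arbitrary and let each $\Pi_i$ be unitarily induced from the discrete spectrum.
The nilpotent orbits of the $\Pi_i$ determine a star-shaped Kac--Moody algebra, a fundamental weight $\lambda$ and a weight $\mu$.
The dimension equation says that $\mu$ and $\lambda$ have the same length. Under this condition we prove that
\emph{the integral \eqref{eq: period} is non-zero if and only if $\mu$ is in the Weyl orbit of $\lambda$, and that it is then Eulerian,
with one explicit $L$-factor for each positive root which is negative on $\mu$}.
This statement and \eqref{eq: ADE} make up Theorem \ref{thm: main}, our main result.

The local ingredients answer other questions from \cite{LM}. We express the spherical function in the Shalika model of $\Sp(\pi,m)$,
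for all $m$ and $n$ and on the whole group, as a sum over Gelfand--Tsetlin patterns of lattices.
Formulas were known for $n=2$ \cite{Sato} and on the elements $\diag(g,1,\dots,1)$ \cite{Zlg}.
We also prove the analogue of Bernstein's theorem on mirabolic invariant pairings and the injectivity of the Kirillov--Shalika map,
for every generic $\pi$. These are Conjectures 4.6 and 3.15 of \cite{LM}.

Integrals of the shape \eqref{eq: period} in which one factor is cuspidal were studied by Ginzburg \cite{Gin1,Gin2};
see also \cite{Tsi,Loh}. The case of three Eisenstein series on $\GL_2$ is due to Zagier \cite{Zag}.
The local theory of \cite{LM} was extended to unequal ranks in \cite{AKY,Ito}.
The $L$-functions in \eqref{eq: ADE} are those which the Langlands--Shahidi method extracts from Eisenstein series on the group with
Lie algebra $\mathfrak g$ \cite{Sha}. Here they come from automorphic forms on a general linear group alone.
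We do not claim new analytic properties for them, and we do not evaluate the archimedean integrals.

The idea of the proof is that repeated Fourier expansion writes \eqref{eq: period} as a sum over tuples of nilpotent matrices with sum zero.
In \S\ref{sec: tuples} we show that at most one tuple can contribute.
The passage from such tuples to star-shaped quivers is that of Crawley-Boevey \cite{CB}, and the dimension equation
is the rigidity condition of Katz \cite{Katz}.
In \S\ref{sec: models} we compute the spherical degenerate Whittaker functions.
In \S\ref{sec: local} we evaluate the unramified integrals by reflecting lattices in a quiver representation,
construct test vectors, and prove a multiplicity one statement.
In \S\ref{sec: global} we show that test vectors at a single finite place make the integral, and every step of its unfolding,
absolutely convergent. Multiplicity one then gives the identity for all vectors.
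In \S\ref{sec: r=2} we return to the setting of \cite{LM}.

\section{Rigid tuples} \label{sec: tuples}

\subsection{Notation}
In this section $F$ is any field of characteristic $0$. Linear maps act on the right.
Fix $1\le k<N$, and put $V=F^N$ and $G=\GL_N$. Let $\eta=(0\ I_k)\in\Mat_{k,N}$ and let $V_0=F^k$ be its row space.
Denote by $Q$ the stabilizer of $V_0$ and by $D$ the stabilizer of $\eta$. The modulus character of $D$ is $\abs{\det}^k$.

For a partition $\mathbf m=(m_1\ge\dots\ge m_n)$ of $N$ let $\Orb_{\mathbf m}$ be the orbit of nilpotent matrices $x$ with
$\rk x^j=m_{j+1}+\dots+m_n$ for all $j$. It has dimension $N^2-\sum m_j^2$.
Fix partitions $\mathbf m_i=(m_{i,1},\dots,m_{i,n_i})$, $i=1,\dots,r$, whose orbits $\Orb_i$ satisfy the dimension equation
\begin{equation} \label{eq: dim}
\sum_i\tfrac12\dim\Orb_i=N(N-k).
\end{equation}
We always assume that we are in one of the following two cases.
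\begin{itemize}
\item[(M)] $k=1$.
\item[(S)] $(n_1,\dots,n_r)$ is as in \eqref{eq: table}, $N=kN_1$, and $m_{i,j}=N/n_i$ for all $i,j$.
\end{itemize}
In case (S), equation \eqref{eq: dim} follows from $\sum_i(1-1/n_i)=2-2/N_1$.

Consider the tree with a central vertex $0$ and $r$ legs, the $i$-th leg having the vertices $(i,1),\dots,(i,n_i-1)$, numbered outward.
Let $\mathfrak g$ be the corresponding Kac--Moody algebra, $\alpha_u$ its simple roots, $\Weyl$ its Weyl group,
and $(\cdot,\cdot)$ the invariant form with $(\alpha_u,\alpha_u)=2$. Fix a weight $\lambda$ with $(\lambda,\alpha_u)=k\delta_{u,0}$ and put
\[
\mu=\lambda-N\alpha_0-\sum_{i,j}(m_{i,j+1}+\dots+m_{i,n_i})\alpha_{i,j}.
\]
Then $(\mu,\alpha_{i,j})=m_{i,j}-m_{i,j+1}\ge0$ and $(\lambda-\mu,\lambda-\mu)=2N^2-\sum\dim\Orb_i$.
Thus \eqref{eq: dim} means that $(\mu,\mu)=(\lambda,\lambda)$.
In case (S) we have $\mu=-\lambda\in\Weyl\lambda$, since the opposition involution fixes the vertex $0$.

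\subsection{Framed modules}
A \emph{framed module} $X$ consists of finite-dimensional $\frac12\Z$-graded spaces $X_u$, a map $X_u\to X_{u'}$ for each ordered pair
of adjacent vertices, and a map $F^k\to X_0$. All maps have degree $\frac12$, and $F^k$ is placed in degree $-\frac12$.
Let $Y_u=\bigoplus_{u'\sim u}X_{u'}$, with an additional summand $F^k$ if $u=0$. The maps assemble to
\[
Y_u\xrightarrow{\ \mathrm{in}\ }X_u\xrightarrow{\ \mathrm{out}\ }Y_u,
\]
where $\mathrm{out}$ has no component in $F^k$. We require that $\mathrm{in}$ is onto and vanishes on the image of $\mathrm{out}$.
By induction on the degree, $X$ is generated by $F^k$. Isomorphisms are required to be the identity on $F^k$.
The \emph{weight} of $X$ is $\lambda-\sum\dim X_u\,\alpha_u$.

The composite $y_u:Y_u\to Y_u$ has square zero, and the conditions at the other vertices involve $X_u$ only through $y_u$.
We may therefore replace $X_u$ by any graded space $X_u'$ with $\coker y_u\twoheadrightarrow X_u'\twoheadrightarrow\im y_u$.
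The following lemma is a graded form of known facts about quiver varieties \cite{Nak,ST}.

\begin{lemma} \label{lem: framed}
\begin{enumerate}
\item The weight $\nu$ of a framed module satisfies $(\nu,\nu)\le(\lambda,\lambda)$, with equality only if $\nu\in\Weyl\lambda$.
\item For $w\in\Weyl$ there is a unique framed module $X(w\lambda)$ of weight $w\lambda$.
If $s_uw>w$ then $X(w\lambda)$ and $X(s_uw\lambda)$ differ only at $u$, where they are $\im y_u$ and $\coker y_u$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
The reflection $s_u$ replaces $\dim X_u$ by $\dim Y_u-\dim X_u$. This preserves the interval $[\rk y_u,\dim Y_u-\rk y_u]$,
so the set of weights is $\Weyl$-stable. All weights are $\le\lambda$, so in the first part we may assume that $\nu$ is dominant. Then
$(\lambda,\lambda)-(\nu,\nu)=(\lambda+\nu,\lambda-\nu)\ge k\dim X_0$, and $X_0=0$ implies $X=0$.

If $s_uw>w$ then $w^{-1}\alpha_u>0$. Hence neither $w\lambda+j\alpha_u$ nor $s_uw\lambda-j\alpha_u$ is a weight for $j>0$.
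Thus $X_u=\im y_u$ in weight $w\lambda$ and $X_u=\coker y_u$ in weight $s_uw\lambda$.
Exchanging the two is a bijection on isomorphism classes, and the second part follows by induction on the length of $w$.
\end{proof}

\subsection{}
A \emph{tuple} is a finite-dimensional graded space $M=\bigoplus_{d\ge0}M_d$ with $M_0=F^k$, together with endomorphisms
$x_1,\dots,x_r$ of degree one such that
\[
x_1+\dots+x_r=0,\qquad M_{d+1}=M_dx_1+\dots+M_dx_r\quad(d\ge0).
\]

\begin{proposition} \label{prop: rigid}
A tuple of dimension $N$ with $x_i\in\overline{\Orb_i}$ for all $i$ exists if and only if $\mu\in\Weyl\lambda$.
In that case it is unique up to an isomorphism fixing $M_0$, it is defined over $\Q$, and $x_i\in\Orb_i$.
Moreover $M=F^k\otimes M'$, where $M'$ is a tuple with $\dim M'_0=1$.
\end{proposition}

\begin{proof}
Given such a tuple, let $X_0=M$ and let $X_{i,j}$ be $Mx_i^j$ with its degrees lowered by $j/2$.
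Take $x_i$ for the outward maps, and $(-1)^{j-1}$ times the inclusion for the inward map leaving $(i,j)$.
This is a framed module of weight $\mu+\beta$, where $\beta\ge0$ is supported on the legs.
We have $(\mu,\beta)\ge0$, and $(\beta,\beta)>0$ unless $\beta=0$. By Lemma \ref{lem: framed}, $\beta=0$, $\mu\in\Weyl\lambda$ and $X=X(\mu)$.
This gives necessity, uniqueness and $x_i\in\Orb_i$.

For the existence we may assume that $F=\Q$ and $k=1$, since in case (S) we can then take $k$ copies. Let $X=X(\mu)$.
At a vertex $u$ of a leg we have $(\mu,\alpha_u)\ge0$, so $X_u=\im y_u$ and $\mathrm{out}$ is injective.
We claim that the outward map into $u$ is onto and the inward map from $u$ is injective.
This is clear at the end of a leg. It passes from $(i,j+1)$ to $(i,j)$ because the two paths of length two from $(i,j)$ to itself
give opposite maps. Let $x_i$ be the composite $X_0\to X_{i,1}\to X_0$ (or zero if $n_i=1$). By the claim, $(X_0,x_1,\dots,x_r)$ is a tuple and
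$\rk x_i^j=\dim X_{i,j}$.
\end{proof}

If $\mu\in\Weyl\lambda$ we identify $M$ with $V=\bigoplus V_d$, extending the identity on $V_0$.
We write $\iota(h)=h\otimes1$ for $h\in\GL_k$. It commutes with the $x_i$, and $\eta\iota(h)=h\eta$.

\section{The models} \label{sec: models}

\subsection{}
Let $F$ be a $p$-adic field with ring of integers $\oo$, uniformizer $\varpi$ and residue field of size $q$,
and let $\psi$ be a non-trivial character of $F$. In this section the grading $V=\bigoplus V_d$ is arbitrary.
Let $U$ be the group of $u\in G$ such that $u-1$ lowers degrees. An endomorphism $x$ of degree one defines the character
$\psi_x(u)=\psi(\tr x(u-1))$ of $U$.

For an irreducible representation $\sigma$ of $G$, let $\Orb(\sigma)$ be the nilpotent orbit whose Jordan blocks are the orders of
the successive highest derivatives of $\sigma$. Thus $\Orb(\sigma)=\Orb_{\mathbf m}$, where $\mathbf m$ lists the lengths of the Zelevinsky segments of $\sigma$,
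a segment of supercuspidal representations of $\GL_e$ being counted $e$ times \cite{Zel}.
By \cite[I.16, I.17, II.2]{MW1} and \cite{Var}, the twisted coinvariants satisfy
\begin{equation} \label{eq: MW}
\sigma_{U,\psi_x}=0\ \text{ if }x\notin\overline{\Orb(\sigma)},\qquad\dim\sigma_{U,\psi_x}=1\ \text{ if }x\in\Orb(\sigma).
\end{equation}
In the latter case we call the image of $\sigma$ in $\Ind_U^G\psi_x$ the \emph{$x$-model} of $\sigma$.

\subsection{The spherical function}
Assume that $\psi$ has conductor $\oo$. Let $x\in\Orb_{\mathbf m}$ be of degree one, and let $V_\oo$ be a graded lattice such that
$V_\oo x^j=V_\oo\cap Vx^j$ for all $j$. Put $K=\GL(V_\oo)$. As before, we lower the degrees of $Vx^j$ by $j/2$.
For a graded lattice $\Lambda$ in $Vx^j$, let $q^{[\Lambda_d]}$ be the volume of $\Lambda_d$ relative to the corresponding piece of $V_\oo x^j$,
and let $[\Lambda]=\sum_d[\Lambda_d]$. For two such lattices set
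\[
\{\Lambda,\Lambda'\}=\tfrac12\sum_{d,e}\sgn(e-d)\bigl(\rk\Lambda'_e\cdot[\Lambda_d]-\rk\Lambda_d\cdot[\Lambda'_e]\bigr).
\]
Thus $q^{2\{\Lambda,\Lambda'\}}$ is the ratio of the volumes of the negative and the positive parts of $\Hom(\Lambda',\Lambda)$.
If $g\in G$ preserves the grading and $\Lambda=V_\oo g^{-1}$ then $\abs{\det g}=q^{-[\Lambda]}$, and the modulus of $g$ on $U$ is
$\delta(g)=q^{\{\Lambda,\Lambda\}}$.

\begin{theorem} \label{thm: spherical}
Let $\chi_1,\dots,\chi_n$ be unramified characters such that
$\sigma_z=\chi_1\circ\det_{m_1}\times\dots\times\chi_n\circ\det_{m_n}$ is irreducible, where $z_j=\chi_j(\varpi)$.
The $x$-model of $\sigma_z$ contains a $K$-invariant function $W_z$ with $W_z(1)=1$. If $g$ preserves the grading then
\begin{equation} \label{eq: spherical}
W_z(g)=\sum\prod_{j=1}^nz_j^{[\Lambda^{j-1}]-[\Lambda^j]}\prod_{j=1}^{n-1}q^{\{\Lambda^{j-1},\Lambda^j\}-\{\Lambda^j,\Lambda^j\}}.
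\end{equation}
The (finite) sum is over graded lattices $\Lambda^j\subset Vx^j$ with $\Lambda^0=V_\oo g^{-1}$ and $\Lambda^{j-1}x\subset\Lambda^j\subset\Lambda^{j-1}$.
\end{theorem}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. The induction step is a theta lift of models, as in \cite{GZ}.
Let $V'=Vx$, of dimension $N'$, with groups $G'$, $U'$ and endomorphism $x'=x|_{V'}$.
Let $a:V\to V'$ be given by $x$ and let $b:V'\to V$ be the inclusion. Both have degree $\frac12$.
The group $G'\times G$ acts on $\swrz(\Hom(V',V))$ by
\[
\Omega(h,g)\phi(\xi)=\chi_1(\det g/\det h)\abs{\det h}^{-N/2}\abs{\det g}^{N'/2}\phi(h^{-1}\xi g).
\]
Put $\mathcal L(\phi)=\int\phi(b+\xi)\psi(-\tr a\xi)\,d\xi$, where $\xi$ ranges over the negative part of $\Hom(V',V)$.
Since $ab=x$ and $ba=x'$, a change of variables gives $\mathcal L\circ\Omega(u',u)=\psi_{x'}(u')^{-1}\psi_x(u)\mathcal L$.

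Assume first that $z$ is in general position, and let $\sigma'$ be the product of the last $n-1$ factors of $\sigma_z$.
For $W'$ in the $x'$-model of $\sigma'$ consider
\begin{equation} \label{eq: lift}
g\mapsto\int_{U'\backslash G'}W'(h)\mathcal L(\Omega(h,g)\phi)\,dh.
\end{equation}
If $h$ preserves the grading and $\mathcal L(\Omega(h,1)\phi)\ne0$ then $h^{-1}b$ and $ah$ are bounded, hence so are $h^{\pm1}$.
The integrand is therefore compactly supported, and \eqref{eq: lift} is a $G$-map $(\Omega\otimes\sigma')_{G'}\to\Ind_U^G\psi_x$.
Stratify $\Hom(V',V)$ by rank. The open stratum contributes $\sigma_z$ to the coinvariants.
The stratum of a non-injective $\xi$ contributes only if a Jacquet module of $\sigma'$ has a certain central exponent on $\GL(\ker\xi)$,
which varies with $z_1$. This does not happen in general position. Hence \eqref{eq: lift} lies in the $x$-model of $\sigma_z$.

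Take $W'$ spherical and $\phi$ the characteristic function of $\Hom(V_\oo x,V_\oo)$.
If $g$ and $h$ preserve the gradings and define the lattices $\Lambda$ and $\Lambda'$, then $\mathcal L(\Omega(h,g)\phi)$ is
$z_1^{[\Lambda]-[\Lambda']}q^{\{\Lambda,\Lambda'\}}$ if $\Lambda x\subset\Lambda'\subset\Lambda$, and zero otherwise.
The Iwasawa decomposition of $G'$ gives \eqref{eq: spherical}. For $g=1$ the sum has a single term.

The values of $W_z$ are Laurent polynomials in $z$, so $W_z\in\Ind_U^G\psi_x$ is defined for all $z$.
Let $\sigma_{z_0}$ be irreducible and let $v_z\in\sigma_z$ be the standard spherical vector.
We have to show that an element $f$ of the Hecke algebra which kills $v_{z_0}$ kills $W_{z_0}$.
Let $f$ be left $K'$-invariant, and choose left $K'$-invariant $f_j$ such that the $f_jv_{z_0}$ form a basis of $\sigma_{z_0}^{K'}$.
Near $z_0$ we have $fv_z=\sum c_j(z)f_jv_z$ with $c_j$ regular and $c_j(z_0)=0$.
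The same relation holds for $W_z$ in general position, hence at $z_0$.
\end{proof}

\subsection{Fourier coefficients} \label{sec: fourier}
Let now $F$ be a number field and $\psi$ a non-trivial character of $F\backslash\A$.
We say that an irreducible space $\Pi$ of automorphic forms on $G(\A)$ is \emph{of Arthur type} $\mathbf m$ if
$\Pi\simeq\Sp(\pi_1,a_1)\times\dots\times\Sp(\pi_t,a_t)$ with $\pi_b$ unitary cuspidal on $\GL_{e_b}$,
and $\mathbf m$ consists of the $a_b$, repeated $e_b$ times.
By \cite{MW2,Ber} we have $\Orb(\Pi_v)=\Orb_{\mathbf m}$ at all finite places, and almost all $\Pi_v$ are of the form $\sigma_z$.
For a rational $x\in\Orb_{\mathbf m}$ of degree one and $\varphi\in\Pi$ put
\[
W_\varphi(g)=\int_{U(F)\backslash U(\A)}\varphi(ug)\psi_x(u)^{-1}\,du.
\]
By \eqref{eq: MW} and Theorem \ref{thm: spherical}, for a large enough finite set $S$ of places we have
\begin{equation} \label{eq: factor}
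W_\varphi(g)=W_\varphi(g_S)\prod_{v\notin S}W_{z_v}(g_v).
\end{equation}

\begin{lemma} \label{lem: nonzero}
The map $\varphi\mapsto W_\varphi$ is non-zero, hence injective.
\end{lemma}

\begin{proof}
By \cite{MW1}, only orbits in $\overline{\Orb_{\mathbf m}}$ support Fourier coefficients of $\Pi$.
For a maximal such orbit, the coefficient is non-zero for every compatible grading, by \cite[Theorem C]{GGS} and \cite[Theorem B]{GGKPS}.
So it is enough to find one non-zero coefficient attached to $\Orb_{\mathbf m}$.

Fix a finite place $v$ and let $n$ be the order of the highest derivative of $\Pi_v$.
Fourier expansion along the mirabolic subgroup $P$ writes $\varphi$ as a sum of $P(F)$-translates of coefficients $\varphi^{(j)}$,
where $\varphi^{(j)}(1)$ factors through the $j$-th derivative of $\Pi_v$.
Take $\varphi\ne0$ whose $v$-component lies in the bottom piece of the Bernstein--Zelevinsky filtration of $\Pi_v|_P$.
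On $G(\A^v)$ only $j=n$ contributes, and $\varphi$ does not vanish there by weak approximation. So $\varphi^{(n)}\ne0$.
The restrictions to $\GL_{N-n}(\A)$ of its translates span a space of automorphic functions which is isotypic at $v$,
for a twist of the irreducible highest derivative. The argument used nothing more, so it can be repeated.
We end with a non-zero coefficient along the maximal unipotent subgroup, attached to $\Orb(\Pi_v)$.
\end{proof}

\section{Local zeta integrals} \label{sec: local}

Let $F$ be $p$-adic and let $\sigma_i$ be irreducible representations of $G$ with $\Orb(\sigma_i)=\Orb_i$.
Until \S\ref{sec: chains} assume that $\mu\in\Weyl\lambda$, so that $V$ carries the tuple of Proposition \ref{prop: rigid}.
For $W_i$ in the $x_i$-model of $\sigma_i$ and $\Phi\in\swrz(\Mat_{k,N}(F))$ put
\begin{equation} \label{eq: zeta}
Z(W_1,\dots,W_r,\Phi,s)=\int_{U\backslash G}W_1(g)\cdots W_r(g)\Phi(\eta g)\abs{\det g}^s\,dg.
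\end{equation}
The integrand is well defined because $\sum x_i=0$.
The integral converges for $\Re s\gg0$ by the (self-contained) estimate in the proof of Lemma \ref{lem: conv}.
Let $V_\oo$ be the lattice generated by $\oo^k$ under the $x_i$.

\subsection{The unramified computation}
Let $\sigma_i=\sigma_{z_i}$ with $z_i=(z_{i,1},\dots,z_{i,n_i})$. For $\beta=\sum\beta_u\alpha_u$ define $z^\beta$ multiplicatively by
\[
z^{\alpha_0}=z_{1,1}\cdots z_{r,1},\qquad z^{\alpha_{i,j}}=z_{i,j+1}/z_{i,j}.
\]
For a root $\beta$ put $h_\beta=-(\mu,\beta)$. Only finitely many positive roots have $h_\beta>0$, and they are real.

\begin{theorem} \label{thm: unram}
Exclude finitely many residual characteristics, depending only on the partitions $\mathbf m_i$.
Let $\psi$ have conductor $\oo$, let $W_i=W_{z_i}$, let $\Phi$ be the characteristic function of $\Mat_{k,N}(\oo)$,
and give $G(\oo)$ and $U(\oo)$ volume one. Then \eqref{eq: zeta} is equal to
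\begin{equation} \label{eq: Lfactor}
L_\mu(s,z)=\prod_{\beta>0,\ h_\beta>0}\ \prod_{a=0}^{h_\beta-1}\bigl(1-z^\beta q^{a-h_\beta/2-\beta_0(s-k/2)}\bigr)^{-1}.
\end{equation}
\end{theorem}

The proof reflects lattices at one vertex at a time. It is a $p$-adic relative of the toggling of reverse plane partitions in \cite{GPT}.
Similar products occur for vertex functions of zero-dimensional quiver varieties \cite{DS,DJ}.

\begin{proof}
By a lattice in a framed module $X$ we mean a collection of graded lattices $\Lambda_u\subset X_u$ which is stable under all the maps
and contains the image of $\oo^k$. We measure $[\Lambda_{u,d}]$ relative to the lattice generated by $\oo^k$. Define the formal power series
\[
Z_X(\zeta)=\sum_\Lambda\prod_{u,d}(\zeta_uq^{\epsilon_{u,d}})^{[\Lambda_{u,d}]},\qquad
\epsilon_{u,d}=\sum_e\sgn(e-d)\bigl(\tfrac12\dim Y_{u,e}-\dim X_{u,e}\bigr).
\]
By the Iwasawa decomposition and \eqref{eq: spherical}, the integral is the sum over the lattices in $X(\mu)$ of
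\[
q^{-s[\Lambda_0]}\prod_uz^{[\Lambda_u]\alpha_u}q^{-\{\Lambda_u,\Lambda_u\}}\prod_{\text{edges }uu'}q^{\{\Lambda_u,\Lambda_{u'}\}}.
\]
This is $Z_{X(\mu)}(\zeta)$ for $\zeta^\beta=z^\beta q^{-\beta_0(s-k/2)}$; the shift by $k/2$ accounts for the summand $F^k$ of $Y_0$.

Let $X=X(s_uw\lambda)$ and $X'=X(w\lambda)$ with $s_uw>w$, and put $h=(w\lambda,\alpha_u)$. We will show that
\begin{equation} \label{eq: reflect}
Z_X(\zeta)=Z_{X'}(\zeta')\prod_{a=0}^{h-1}(1-\zeta_uq^{a-h/2})^{-1},\qquad\text{where }\zeta'^\beta=\zeta^{s_u\beta}.
\end{equation}
Since $s_u$ permutes the positive roots other than $\alpha_u$, the theorem follows by induction along a reduced word.

Write $Y=Y_u$. By Lemma \ref{lem: framed} there are exact sequences
\begin{equation} \label{eq: exact}
0\to X'_{u,d-1}\to Y_{d-\frac12}\to X_{u,d}\to0.
\end{equation}
They are defined over $\Q$, so we may assume that they are exact on the reference lattices.
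Let $h_d=\dim X_{u,d}-\dim X'_{u,d}$, so that $\sum h_d=h$, and let $\epsilon'$ denote the exponents for $X'$. From \eqref{eq: exact} we get
\begin{equation} \label{eq: eps}
\epsilon_{u,d}=\sum_{e<d}h_e-\frac h2,\qquad\epsilon'_{u,d}=-\epsilon_{u,d+1},\qquad
\epsilon'_{u',d-\frac12}=\epsilon_{u',d-\frac12}+\epsilon_{u,d}\quad(u'\sim u).
\end{equation}
Here $d$ runs over the coset of $\Z$ which carries $X_u$. Put $t_d=\zeta_uq^{\epsilon_{u,d}}$, so that $t_{d+1}=q^{h_d}t_d$.

Fix the lattices at all vertices other than $u$. They give a lattice $\Gamma\subset Y$, which includes $\oo^k$ if $u=0$.
We may assume that $\Gamma y_u\subset\Gamma$, since otherwise there is no contribution to either side.
Let $C_d\subset X_{u,d}$ and $B_d\subset X'_{u,d}$ be the images of $\Gamma_{d-\frac12}$, and let $B'_d=X'_{u,d}\cap\Gamma_{d+\frac12}$.
The admissible lattices $\Lambda'\subset X'_{u,d}$ are those between $B_d$ and $B'_d$.
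The admissible lattices in $X_{u,d}$ are those between $C_d$ and the inverse image of $B'_d$.
As $F/\oo$ is divisible, they correspond to the finite submodules of $(F/\oo)^{h_d}\oplus A_d$, where $A_d=B'_d/B_d$.

Such a submodule is determined by its intersection $A'$ with $(F/\oo)^{h_d}$, its image $A$ in $A_d$, and a homomorphism
$A\to(F/\oo)^{h_d}/A'\simeq(F/\oo)^{h_d}$. There are $\abs{A}^{h_d}$ homomorphisms,
and the generating function of the $A'$ by length is the classical one for lattices of rank $h_d$. Hence
\[
\sum_{\Lambda_{u,d}}t_d^{[\Lambda_{u,d}]}=t_d^{[C_d]}\prod_{a=0}^{h_d-1}(1-q^at_d)^{-1}\sum_{A\subset A_d}t_{d+1}^{\operatorname{length}A}.
\]
The finite module $A_d$ is isomorphic to its dual, so we may replace the length of $A$ by that of $A_d/A$.
The last sum becomes $\sum_{\Lambda'}t_{d+1}^{[B'_d]-[\Lambda']}$.
Now multiply over $d$. By \eqref{eq: exact} we have $[C_d]+[B'_{d-1}]=[\Gamma_{d-\frac12}]$, so we obtain
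\[
\prod_{a=0}^{h-1}(1-\zeta_uq^{a-h/2})^{-1}\ \prod_d\Bigl(t_d^{[\Gamma_{d-1/2}]}\sum_{B_d\subset\Lambda'\subset B'_d}t_{d+1}^{-[\Lambda']}\Bigr).
\]
By \eqref{eq: eps}, the weight of $(u,d)$ in $Z_{X'}(\zeta')$ is $t_{d+1}^{-1}$, and the weight of a neighbor $(u',d-\frac12)$ is
$t_d$ times its weight in $Z_X(\zeta)$. The other weights are unchanged. This proves \eqref{eq: reflect}.
\end{proof}

\begin{remark} \label{rem: L}
Let $\hat H=\prod_{i,m}\GL_{n(i,m)}(\C)$, where $n(i,m)$ is the multiplicity of $m$ in $\mathbf m_i$. We view $z$ as an element of $\hat H$.
The simple roots of $\hat H$ are the $\alpha_{i,j}$ orthogonal to $\mu$.
So for $j,h>0$ the root spaces with $\beta_0=j$ and $h_\beta=h$ form a representation of $\hat H$ with weights $z^\beta$,
and \eqref{eq: Lfactor} is a product of Langlands $L$-factors.
In case (S) we have $h_\beta=k\beta_0$, and \eqref{eq: Lfactor} is the local factor of the product in \eqref{eq: ADE}.
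\end{remark}

\subsection{Test vectors}
We return to arbitrary $F$, $\psi$ and $\sigma_i$. Let $K_\ell=1+\varpi^\ell\End(V_\oo)$.
By the Jacquet module along a subspace we mean the one with respect to its stabilizer.
The following vectors are of the kind introduced by Howe and Rodier and used in \cite{MW1}.

\begin{lemma} \label{lem: test}
For large $\ell$ there are $K_\ell$-eigenvectors $\xi_i\in\sigma_i$ with the following properties.
\begin{enumerate}
\item If every $\xi_i$ has non-zero image in the Jacquet module along $V'\subset V$, then $\dim V'\ge\frac Nk\dim(V'\cap V_0)$.
\item If $\Phi_\ell$ is the characteristic function of $\eta K_\ell$, then $Z(\xi_1,\dots,\xi_r,\Phi_\ell,s)\ne0$ for all $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $a\in F^*$ such that $\psi(a\,\cdot)$ has conductor $\varpi^{2\ell}\oo$. Let $t\in D$ act on $V_d$ by $a^d$, so that $t^{-1}x_it=ax_i$.
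The functions $\theta_i(g)=\psi(a\tr x_i(g-1))$ are characters of $K_\ell$ with product $1$.
The group $J=tK_\ell t^{-1}$ is the product of $J\cap U$ and its intersection with the opposite parabolic subgroup.
The conjugate of $\theta_i$ is $\psi_{x_i}$ on the first factor. It is trivial on the second, which shrinks to $1$ as $\ell\to\infty$.
Take a function in the $x_i$-model with value $1$ at the identity, project it to this character of $J$, and translate by $t^{-1}$.
For large $\ell$ we get a $(K_\ell,\theta_i)$-eigenvector $\xi_i$ with $\xi_i(t)=1$.

Let $\mathfrak p$ be a parabolic subalgebra with nilradical $\mathfrak n$. Suppose that $\xi_i$ has non-zero image in the coinvariants of $1+\mathfrak n$
for a character $1+n\mapsto\psi(a\tr yn)$. Then this character agrees with $\theta_i$ on $(1+\mathfrak n)\cap K_\ell$.
Since $\mathfrak n^\perp=\mathfrak p$, it follows that
\begin{equation} \label{eq: approx}
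\text{there is $x_i'\in y+\mathfrak p$ with $x_i'\equiv x_i\bmod\varpi^\ell\End(V_\oo)$.}
\end{equation}
In the first part we apply this with $y=0$. It shows that the reduction of $V'\cap V_\oo$ modulo $\varpi$ is stable under the $x_i$.
Since $M=F^k\otimes M'$, a subspace of degree $0$ and dimension $e$ in $V_\oo/\varpi V_\oo$ generates a subspace of dimension $eN/k$.
The first part follows.

For the second part, the integrand is right $K_\ell$-invariant and supported in $DK_\ell$.
Suppose that $g\in D$ and $\xi_i(tg)\ne0$ for all $i$. Applying \eqref{eq: approx} to $g^{-1}Ug$, we get $x'_i\equiv x_i$ such that
$gx_i'g^{-1}-x_i$ does not raise degrees. Choose an $\oo$-basis of $V_\oo$ consisting of vectors $ex_{i_1}\cdots x_{i_j}$,
with $e$ a row of $\eta$. Let $\kappa\in K_\ell$ send each of them to $ex'_{i_1}\cdots x'_{i_j}$.
As $eg=e$, the element $\kappa g^{-1}$ fixes each basis vector modulo lower degrees. Thus $g\in UK_\ell$.
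So the integrand is $\abs{\det t}^s$ times the characteristic function of $UtK_\ell$.
\end{proof}

\subsection{Uniqueness} \label{sec: chains}
We no longer assume that $\mu\in\Weyl\lambda$. The following definitions make sense over any field.
A \emph{chain} $\FF$ of length $d$ is a flag
\[
V_0=\FF_0\subsetneq\dots\subsetneq\FF_{d-1}\subset\FF_d\subset V,\qquad\FF_{d-1}\ne V,
\]
together with a structure $(y_1,\dots,y_r)$ of a tuple on $\bigoplus_{j\le d}\FF_j/\FF_{j-1}$ (where $\FF_{-1}=0$).
It is \emph{complete} if $\FF_d=V$, \emph{stalled} if $\FF_d=\FF_{d-1}$, and \emph{open} otherwise.
Its stabilizer $H_\FF$ in $D$ consists of the elements which preserve the flag and act trivially on $\FF_j/\FF_{j-1}$ for $j\le d$.
Let $U_\FF$ be the unipotent radical of the stabilizer of $\FF_0,\dots,\FF_{d-1}$ in $G$, and $U_\FF^+$ the unipotent radical of $H_\FF$.
Each $y_i$ defines a character $\psi_{y_i}$ of $U_\FF$. For the chain of length $0$ we have $H_\FF=D$ and $U_\FF=1$.
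We will use the following observations, both locally and globally.
\begin{itemize}
\item[(a)] Let $\FF$ be open. Then $U_\FF^+/U_\FF=\Hom(V/\FF_d,\FF_d/\FF_{d-1})$. So the extensions of $\psi_{y_1},\dots,\psi_{y_r}$ to
characters of $U_\FF^+$ with product $1$ correspond to $r$-tuples of maps $\FF_d/\FF_{d-1}\to V/\FF_d$ with sum $0$.
Defining $\FF_{d+1}$ by the sum of their images, we see that they correspond to the chains $\FF'$ of length $d+1$ extending $\FF$.
We have $U_{\FF'}=U_\FF^+$.
\item[(b)] If $\FF$ is stalled then the $\psi_{y_i}$ are trivial on the unipotent radical of the stabilizer of $\FF_d$.
\item[(c)] Call a complete chain \emph{relevant} if $y_i\in\overline{\Orb_i}$ for all $i$.
By Proposition \ref{prop: rigid}, the relevant chains form one $D$-orbit if $\mu\in\Weyl\lambda$, and there are none otherwise.
For the chain $\FF_j=V_{\le j}$, $y_i=x_i$ we have $H_\FF=U_\FF=U$.
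\end{itemize}

Call $s\in\C$ \emph{exceptional} if for some $0<p<N$ there are irreducible subquotients $\rho_i\otimes\rho'_i$ of the normalized Jacquet modules of
the $\sigma_i$ of type $(p,N-p)$ such that
\[
\Hom_{\GL_p}(\rho_1\otimes\dots\otimes\rho_r,\abs{\det}^{(N-p)(1-r/2)-s})\ne0.
\]
By comparing central characters, this happens for only finitely many values of $q^s$.

\begin{proposition} \label{prop: unique}
Let $\tau_i\subset\sigma_i$ be $D$-stable subspaces and let $s$ be non-exceptional. The space
$\Hom_D(\tau_1\otimes\dots\otimes\tau_r,\abs{\det}^{k-s})$ is zero if $\mu\notin\Weyl\lambda$.
Otherwise, its dimension is at most $\prod_i\dim(\tau_i)_{U,\psi_{x_i}}\le1$.
\end{proposition}

\begin{proof}
For a chain of length $d$ put $\Sigma_\FF=\bigotimes_i(\tau_i)_{U_\FF,\psi_{y_i}}$ and
\[
b(\FF)=\dim\Hom_{H_\FF}(\Sigma_\FF,\abs{\det}^{\dim\FF_d-s}).
\]
We have to bound $b$ for the chain of length $0$. Recall that twisted coinvariants are exact.
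If $\FF$ is stalled then by (b) each factor of $\Sigma_\FF$ is a $\GL(V/\FF_d)$-subquotient of a Jacquet module of $\sigma_i$.
It has a finite filtration with isotypic pieces, so $b(\FF)=0$ by the assumption on $s$.
If $\FF$ is complete then by \eqref{eq: MW}, $b(\FF)$ is the product in the statement if $\FF$ is relevant, and zero otherwise.

Let $\FF$ be open. By (a), the coinvariants of $\Sigma_\FF$ under the diagonal $U_\FF^+$ are the compactly supported sections of a
$\GL(V/\FF_d)$-equivariant sheaf on the vector space of extensions $\FF'$, with stalks $\Sigma_{\FF'}$.
The stabilizer of $\FF'$ is the pointwise stabilizer of $\FF_{d+1}/\FF_d$, whose modulus character is $\abs{\det}^{\dim\FF_{d+1}/\FF_d}$.
By Frobenius reciprocity, the equivariant distributions on the orbit of $\FF'$ form a space of dimension $b(\FF')$.
A stable locally closed subset carries no equivariant distribution if none of its orbits does \cite[6.9, 6.15]{BZ}.
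Hence $b(\FF)\le b(\FF')$ whenever $b$ vanishes on all extensions outside the $H_\FF$-orbit of $\FF'$.

By descending induction on the length, $b(\FF)=0$ unless $\FF$ is a truncation of a relevant chain.
By (c), two such truncations of length $d+1$ are $D$-conjugate, and if both extend $\FF$ then they are $H_\FF$-conjugate.
The proposition follows.
\end{proof}

\section{Global integrals} \label{sec: global}

Let $F$ be a number field. In case (M) let $\Pi_i$ be any representation of Arthur type $\mathbf m_i$,
and let $\omega$ be the product of the central characters. In case (S) let $\Pi_i=\Sp(\pi_i,N/n_i)$, realized in the discrete spectrum,
and let $\omega=\prod_i\omega_{\pi_i}^{N_1/n_i}$. For $\Phi\in\swrz(\Mat_{k,N}(\A))$ and $\Re s>k$ put
\[
f_{\Phi,s}(g)=\abs{\det g}^s\int_{\GL_k(\A)}\Phi(h\eta g)\omega(\det h)\abs{\det h}^{Ns/k}\,dh,\qquad
E(g,\Phi,s)=\sum_{\gamma\in Q(F)\backslash G(F)}f_{\Phi,s}(\gamma g).
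\]
Let $\varphi_i\in\Pi_i$. The data are finite under the maximal compact subgroup.
The function $\phi=\varphi_1\cdots\varphi_rE$ is invariant under the center.
Throughout this section $\Re s$ is large in terms of the $\Pi_i$.

\subsection{Regularization}
We recall the construction of \cite{Zyd}, which extends that of \cite{JLR}, for the diagonal subgroup of $G^{r+1}$.
For a standard parabolic subgroup $P=M_PU_P$ let $\phi_P$ be the product of the constant terms of the $r+1$ factors.
The mixed truncation $\Lambda^{T,P}\phi$ is an alternating sum of truncations of the $\phi_{P'}$, $P'\subset P$.
It is rapidly decreasing on $M_P(F)\backslash M_P(\A)^1$, and in the usual notation
\begin{equation} \label{eq: inversion}
\phi(g)=\sum_P\sum_{\gamma\in P(F)\backslash G(F)}\Lambda^{T,P}\phi(\gamma g)\,\tau_P(H_P(\gamma g)-T).
\end{equation}
The integral of the $P$-th term reduces to integrals of exponential polynomials over a cone, whose edges are the cocharacters
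$b_t=\diag(tI_p,I_w)$, $p+w=N$, central in $M_P$. We say that a term has exponent $\theta$ along an edge if its
generalized eigenvalue under $b_t$ has absolute value $\abs t^\theta$.
The integrals converge absolutely if all exponents are smaller than $pw$.
If no exponent is equal to $pw$, they are defined by analytic continuation.
Their sum is then the regularized integral, and it is invariant under right translation.

Let $R$ be the parabolic subgroup of type $(p,w)$. It stabilizes a subspace $V'$ of dimension $w$.
Write $E_R=\sum_aE_{R,a}$, where $E_{R,a}$ comes from the $\gamma$ with $\dim(V_0\gamma\cap V')=a$.
This piece is a sum of integrals of $f_{\Phi,s}$ over a unipotent group of dimension $(k-a)(w-a)$, so its exponent is
\[
(aN/k-w)\Re s+(k-a)(w-a).
\]
Hence the exponents of $\varphi_{1,R}\cdots\varphi_{r,R}E_{R,a}$ are larger than $pw$ if $w<aN/k$, and smaller than $pw$ if $w>aN/k$.
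The equality $w=aN/k$ is impossible for $k=1$. In case (S), $\varphi_{i,R}$ is zero or has exponent $\frac{pw}2(1-1/n_i)$ \cite{MW2}.
So for $w=aN_1$ the total exponent is
\[
pw(1-N_1^{-1})+pwN_1^{-1}(1-N_1^{-1})=pw(1-N_1^{-2})<pw.
\]
Thus $\Per(s)$ is defined, and
\begin{equation} \label{eq: good}
\text{the terms with $w\ge aN/k$ have exponents smaller than $pw$.}
\end{equation}
The exponents are affine in $s$, so $\Per(s)$ inherits a meromorphic continuation from $E$.

\subsection{Convergence}
Assume that $\mu\in\Weyl\lambda$ and fix a finite place $v$. In this subsection each $\varphi_i$ has $v$-component $\xi_i$,
as in Lemma \ref{lem: test}, and $\Phi(\eta g)=0$ unless $g_v\in Q(F_v)K_\ell$.

\begin{lemma} \label{lem: L1}
The function $\abs{\varphi_1\cdots\varphi_r}\sum_\gamma\abs{f_{\Phi,s}(\gamma\,\cdot)}$ is integrable on $\A^*G(F)\backslash G(\A)$,
and $\Per(s)$ is the ordinary integral of $\phi$.
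\end{lemma}

\begin{proof}
Let $P$ stabilize the flag $(V^j)$. Decompose $E_P$ according to the numbers $a_j=\dim(V_0\gamma\cap V^j)$.
Suppose that the corresponding part of $\phi_P(g)$ is non-zero. Then $(\gamma ug)_v\in g_0K_\ell$ for some such $\gamma$,
some $u\in U_P(\A)$ and some $g_0\in Q(F_v)$. Moreover $\varphi_{i,P}(ug)\ne0$ for all $i$.
So every $\xi_i$ has non-zero image in the Jacquet module along $V^j\gamma^{-1}g_0$, and Lemma \ref{lem: test} gives $\dim V^j\ge a_jN/k$.
By \eqref{eq: good}, all exponents of all the $\phi_P$ are in the convergent range.
The same then holds for the $\Lambda^{T,P}\phi$. Hence every term of \eqref{eq: inversion} is integrable, which gives the second assertion.
For the first, apply the same argument to a non-negative section which dominates $\abs{f_{\Phi,s}}$ and is supported in $Q(F_v)K_\ell$ at $v$.
\end{proof}

For a rational chain $\FF$ put
\begin{gather*}
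\varphi^\FF(g)=\prod_i\int_{U_\FF(F)\backslash U_\FF(\A)}\varphi_i(ug)\psi_{y_i}(u)^{-1}\,du,\\
I(\FF)=\int_{H_\FF(F)U_\FF(\A)\backslash G(\A)}\varphi^\FF(g)\Phi(\eta g)\abs{\det g}^s\,dg.
\end{gather*}
Suppose that $\Phi(\eta g)\ne0$ and that $V_0\subset V'\subsetneq V$. By Lemma \ref{lem: test},
\begin{equation} \label{eq: kill}
\text{for some $i$ the image of $g_v\xi_i$ in the Jacquet module along $V'$ is zero.}
\end{equation}
In particular, by (b) the integrand of $I(\FF)$ vanishes if $\FF$ is stalled.

\begin{lemma} \label{lem: conv}
The sum of $I(\FF)$ over the $D(F)$-orbits of chains of positive length converges, even if the integrands are replaced by their absolute values.
For complete chains this holds without any assumption at $v$.
\end{lemma}

\begin{proof}
For an adelic matrix $Y$ put $\norm Y=\prod_{v'}\max(1,\max_{a,b}\abs{Y_{ab}}_{v'})$.
Fix $d\ge1$ and $\FF_0,\dots,\FF_{d-1}$; there are finitely many choices modulo $D(F)$.
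Let $k_j=\dim\FF_j/\FF_{j-1}$ for $j<d$ and $k_d=\dim V/\FF_{d-1}$.
Stacking the blocks of the $y_i$, we describe a chain with this flag by rational matrices $Y_j$ of size $rk_{j-1}\times k_j$, $1\le j\le d$.
Here $Y_j$ has rank $k_j$ for $j<d$, and we may assume that $Y_d\ne0$.
By the Iwasawa decomposition we have to integrate
\[
\sum_{Y_1,\dots,Y_d}\abs{\varphi^\FF(l\kappa)\Phi(\eta l\kappa)}\abs{\det l}^{\Re s}\delta(l)^{-1},\qquad l=\diag(g_d,\dots,g_0),
\]
over $\kappa$ in the maximal compact subgroup, $g_0\in\GL_k(\A)$, and $g_j$ in a Siegel set of $\GL_{k_j}(\A)$ for $j\ge1$.
Up to a bounded factor on the right, $g_j=\diag(t_{j,1},\dots,t_{j,k_j})$ with $t_{j,p}\in\R_{>0}\subset\A^*$ and
$\abs{t_{j,p}}\gg\abs{t_{j,p+1}}$.

Let $p_0$ be the index of the first non-zero column of $Y_d$. (For a complete chain $p_0=1$.)
Let $\mathcal N$ be the largest of the numbers
\[
\norm{g_0},\qquad\norm{l^{-1}y_il}\quad(1\le i\le r),\qquad\abs{t_{d,p}/t_{d,p+1}}\quad(p<p_0).
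\]
We claim that there is $c$, depending only on the $\Pi_i$, such that for all $A$, uniformly in the $Y_j$,
\begin{equation} \label{eq: gauge}
\abs{\varphi^\FF(l\kappa)\Phi(\eta l\kappa)}\ll_A(\norm l\norm{l^{-1}})^c\mathcal N^{-A}.
\end{equation}
It suffices to prove this for each of the numbers separately. The $\varphi_i$ have uniform moderate growth, and the decay in $\norm{g_0}$ comes from $\Phi$.
The decay in $\norm{l^{-1}y_il}$ is the usual one for Fourier coefficients: smoothness confines the finite part of $l^{-1}y_il$ to a compact set,
and one integrates by parts at infinity.
Let $p<p_0$. The span of the last $k_d-p$ basis vectors of $V/\FF_{d-1}$ defines a subspace $\FF_d\subset V'\subsetneq V$.
Each factor of $\varphi^\FF$ is left invariant under the rational points of the abelian unipotent radical of type $(p,k_d-p)$ in $\GL_{k_d}$.
By the same integration by parts, it differs from its constant term along this group by
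$O_A((\norm l\norm{l^{-1}})^{c/r}\abs{t_{d,p}/t_{d,p+1}}^{-A})$.
These constant terms factor through the Jacquet modules along $V'$, so by \eqref{eq: kill} one of them is zero. This proves \eqref{eq: gauge}.

We have $\norm{Y_jg_j}\ll\norm{g_{j-1}}\prod_i\norm{l^{-1}y_il}$ and $\norm{g_j}\ll\max(1,\abs{t_{j,1}})$.
By the product formula, $\abs{t_{j,p}}\ll\norm{Y_jg_j}$ if the $p$-th column of $Y_j$ is non-zero.
We use this with $p=1$ for $j<d$ and with $p=p_0$ for $j=d$. By induction on $j$, all the $\norm{Y_jg_j}$ and $\norm{g_j}$
are bounded by a fixed power of $\mathcal N$.
For a fixed large $A_0$ we have $\sum_Y\norm{Yg_j}^{-A_0}\ll\norm{g_j^{-1}}^{A_0}$, and also $\norm{g_j^{-1}}\ll\norm{g_j}^{k_j}\abs{\det g_j}^{-1}$.
So the function to be integrated is
\[
\ll_A\prod_{j=0}^d\norm{g_j}^{-A}\abs{\det g_j}^{\Re s-c'}
\]
with $c'$ independent of $A$. For $\Re s>c'+N$ and large $A$ this is integrable even over $\prod_j\GL_{k_j}(\A)$.
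\end{proof}

\subsection{Unfolding}
The data $\varphi_i$ and $\Phi$ are now arbitrary. If $\mu\in\Weyl\lambda$, let $W_{\varphi_i}$ be the coefficient of \S\ref{sec: fourier}
with respect to $x_i$, and put
\[
\mathcal Z(s)=\int_{U(\A)\backslash G(\A)}W_{\varphi_1}(g)\cdots W_{\varphi_r}(g)\Phi(\eta g)\abs{\det g}^s\,dg.
\]
It converges by Lemma \ref{lem: conv}. Let $Z_S(s)$ be the same integral over $U(F_S)\backslash G(F_S)$.

\begin{theorem} \label{thm: main}
In case (M) or (S) the following holds for $\Re s\gg0$.
\begin{enumerate}
\item If $\mu\notin\Weyl\lambda$ then $\Per(s)=0$ for all data.
\item If $\mu\in\Weyl\lambda$, which is always so in case (S), then for any sufficiently large $S$
\[
\Per(s)=c\,\mathcal Z(s)=c\,Z_S(s)\prod_{v\notin S}L_\mu(s,z_v).
\]
Here $c>0$ depends only on the Haar measures, $z_v$ is the parameter of $(\Pi_{1,v},\dots,\Pi_{r,v})$, and $L_\mu$ is given by \eqref{eq: Lfactor}.
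\item If $\mu\in\Weyl\lambda$ then for each such $s$ there are data with $\Per(s)\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a finite place $v$ and the data away from $v$. The sections $f_{\Phi_v,s}$ fill up a degenerate principal series $I_v(s)$,
and $\Per(s)$ is a $G(F_v)$-invariant form on $\Pi_{1,v}\otimes\dots\otimes\Pi_{r,v}\otimes I_v(s)$.
By Frobenius reciprocity, the space of such forms embeds in $\Hom_D(\bigotimes_i\Pi_{i,v},\abs{\det}^{k-s})$.
So the first part follows from Proposition \ref{prop: unique}.

Let $\mu\in\Weyl\lambda$. We first check that
\begin{equation} \label{eq: equiv}
\prod_iW_{\varphi_i}(\iota(h)g)=\omega(\det h)\prod_iW_{\varphi_i}(g),\qquad h\in\GL_k(\A).
\end{equation}
At a finite place $\iota(\GL_k)$ acts by a character on the lines \eqref{eq: MW}.
At almost all places we find this character from \eqref{eq: spherical} with $g=\iota(h)$. There is a single term, $\Lambda^j=\Lambda^0x_i^j$,
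and all the brackets vanish because $[\Lambda^j_d]$ is proportional to $\rk\Lambda^j_d$. This gives $\prod_j\chi_{i,j}(\det h)^{m_{i,j}/k}$.
Thus \eqref{eq: equiv} holds on $\GL_k(\A^S)$. It also holds on $\GL_k(F)$, hence everywhere by weak approximation.

By \eqref{eq: equiv}, $\mathcal Z(s)$ and the local integral \eqref{eq: zeta} depend on $\Phi_v$ only through $f_{\Phi_v,s}$.
So they lie in the same space of invariant forms as $\Per(s)$. By Proposition \ref{prop: unique} and Lemma \ref{lem: test}, this space is one-dimensional,
and a form in it is determined by its value on $\xi_1,\dots,\xi_r,\Phi_\ell$.
It is therefore enough to prove $\Per(s)=c\,\mathcal Z(s)$ for data with these $v$-components.

For $h\in\GL_k(\A)^1$ let $I_h(\FF)$ be the integral $I(\FF)$ for the function $\Phi(h^{-1}\cdot)$, which satisfies the support condition at $v$.
Let $\FF^0$ be the chain of length $0$. By Lemma \ref{lem: L1} (applied also to a majorant of $\abs\Phi$) we may unfold the Eisenstein series
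and absorb the positive scalars of $\GL_k(\A)$ into the center of $G(\A)$. Up to a positive constant we get
\begin{equation} \label{eq: first}
\Per(s)=\int_{\GL_k(F)\backslash\GL_k(\A)^1}I_h(\FF^0)\,\omega(\det h)^{-1}\,dh,
\end{equation}
where $I_h(\FF^0)$ converges absolutely for almost all $h$. Fix such an $h$.
If $\FF$ is open, integrate first over the compact abelian group $U^+_\FF(F)U_\FF(\A)\backslash U_\FF^+(\A)$,
and expand each factor of $\varphi^\FF$ in its Fourier series. By (a) we obtain
\[
I_h(\FF)=\sum_{\FF'}I_h(\FF'),
\]
where $\FF'$ runs over the $H_\FF(F)$-orbits of extensions of $\FF$. Lemma \ref{lem: conv} justifies this step and its iteration, which ends after at most $N$ steps.
The stalled chains contribute zero. By \eqref{eq: MW} a complete chain contributes only if it is relevant.
By (c) a single term remains. It is $\mathcal Z(s)$ for the function $\Phi(h^{-1}\cdot)$, which by \eqref{eq: equiv} equals $\omega(\det h)\mathcal Z(s)$.
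Since the domain in \eqref{eq: first} has finite volume, $\Per(s)=c\,\mathcal Z(s)$.
The Euler product follows from \eqref{eq: factor} and Theorem \ref{thm: unram}.

For the last part we work over $F_S$. Let $\FF^0,\dots,\FF^e$ be the truncations of the chain $(V_{\le j},x_i)$, with stabilizers
$D=H_0\supset\dots\supset H_e=U$. For $W_i=W_{\varphi_i}$ put
\[
Z_d(W_1,\dots,W_r)=\int_{U\backslash H_d}W_1(g)\cdots W_r(g)\abs{\det g}^{s-\dim V_{\le d}}\,dg.
\]
By the estimate in Lemma \ref{lem: conv}, these forms and $Z_S$ converge and extend continuously to smooth vectors.
Suppose that $Z_S(s)$ vanishes for all data. Varying $\Phi$ we get $Z_0=0$. For $u_1,\dots,u_r\in U_{\FF^{d+1}}$ we have
\[
Z_d(u_1W_1,\dots,u_rW_r)=\int_{H_{d+1}\backslash H_d}\prod_i\psi_{x_i}(gu_ig^{-1})\ Z_{d+1}(gW_1,\dots,gW_r)\abs{\det g}^{s-\dim V_{\le d}}\,dg.
\]
Since $H_{d+1}$ is the stabilizer in $H_d$ of these $r$ characters, this is the Fourier transform of a finite measure on their orbit.
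So $Z_d=0$ implies $Z_{d+1}=0$. Thus $Z_e=\prod_iW_i(1)$ vanishes identically, contrary to Lemma \ref{lem: nonzero} and \eqref{eq: factor}.
\end{proof}

In view of Remark \ref{rem: L}, this proves \eqref{eq: ADE}. For factorizable data, \eqref{eq: MW} shows that $Z_S$ is the product of the integrals \eqref{eq: zeta}
at the finite places of $S$ and an archimedean integral.

\begin{example}
Let $\pi_1,\pi_2$ be cuspidal on $\GL_2$ and $\pi_3$ cuspidal on $\GL_n$, and put $\chi=\omega_{\pi_1}\omega_{\pi_2}$.
The integral of $\Sp(\pi_1,n)\otimes\Sp(\pi_2,n)\otimes\Sp(\pi_3,2)$ against the mirabolic Eisenstein series of $\GL_{2n}$ represents
\[
L(s,\pi_1\times\pi_2\times\pi_3)\,L(2s,\pi_3,\wedge^2\otimes\chi)\,L(2s-1,\pi_3,\wedge^2\otimes\chi).
\]
\end{example}

\begin{example}
Let $k=1$, $r=N$ and $\mathbf m_i=(N-1,1)$ for all $i$. Then $\mu=s_0s_{1,1}\cdots s_{N,1}s_0\lambda$.
So the regularized integral of $N+1$ mirabolic Eisenstein series on $\GL_N$, the first $N$ of them on the unitary axis, is non-zero and Eulerian.
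In particular, the number of non-trivial factors in a non-zero integral is unbounded.
\end{example}

\section{The case $r=2$} \label{sec: r=2}

Take the first column of \eqref{eq: table} and write $m=k$. The tuple is $F^m[x]/(x^n)$ with $x_1=x$ and $x_2=-x$.
Up to a permutation of the basis, the $x$-model is the Shalika model of \cite{LM}, and $D$ and \eqref{eq: zeta} are the group and the integral considered there.
So Theorem \ref{thm: main} contains the identity anticipated in \cite[\S7]{LM}.
We finish with two local consequences. Let $F$ be $p$-adic.

\begin{corollary}
Let $\Sp(\pi,m)$ be unramified, let $z_1,\dots,z_n$ be the Satake parameters of $\pi$, and let $\psi$ have conductor $\oo$.
For $g=\diag(g_1,\dots,g_n)$ with $g_i\in\GL_m$, the normalized spherical function in the Shalika model is
\[
W(g)=\delta(g)^{\frac12}\sum\prod_{j=1}^nz_j^{[\Lambda^{j-1}]-[\Lambda^j]}.
\]
The sum is over the triangular arrays of lattices $\Lambda^j_d\subset F^m$ ($j,d\ge0$, $j+d<n$) such that
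$\Lambda^0_d=\oo^mg_{n-d}^{-1}$ and $\Lambda^{j-1}_d\subset\Lambda^j_d\subset\Lambda^{j-1}_{d+1}$,
and $[\Lambda^j]=\sum_d\log_q\operatorname{vol}\Lambda^j_d$.
\end{corollary}

\begin{proof}
All non-zero graded pieces have rank $m$, so $2\{\Lambda^{j-1},\Lambda^j\}=\{\Lambda^{j-1},\Lambda^{j-1}\}+\{\Lambda^j,\Lambda^j\}$.
The exponent of $q$ in \eqref{eq: spherical} telescopes to $\frac12\{\Lambda^0,\Lambda^0\}$.
\end{proof}

For $m=1$ this is Shintani's formula, with the Schur polynomial written as a sum over Gelfand--Tsetlin patterns.

For a supercuspidal representation $b$ and $j\in\Z$ write $b+j=b\abs{\det}^j$.
As in \cite{LM}, an irreducible representation is called $m$-homogeneous if all its Zelevinsky segments have length $m$.

\begin{theorem}
Let $\sigma$ be an $m$-homogeneous representation of $\GL_{mn}$.
Then every $D$-invariant bilinear form on $\sigma\times\sigma^\vee$ is $G$-invariant,
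and a function in the Shalika model of $\sigma$ is determined by its restriction to $D$.
\end{theorem}

\begin{proof}
We claim that $s=m$ is not exceptional for $(\sigma,\sigma^\vee)$. Granting this, the first assertion follows from Proposition \ref{prop: unique}.
For the second, the functions which vanish on $D$ form a $D$-stable subspace $\tau$ with $\tau_{U,\psi_x}=0$.
By the same proposition the canonical pairing vanishes on $\tau\times\sigma^\vee$, so $\tau=0$.

Suppose that $s=m$ is exceptional. In the notation of \S\ref{sec: chains}, $\rho_1\abs{\det}^m\simeq\rho_2^\vee$ for some $p>0$.
Let $f(b)$ be the multiplicity of the segment $[b-m+1,b]$ in $\sigma$, and put $B_t=\{b:f(b)\ge t\}$ for $t\ge1$.
Then $\sigma$ is a subquotient of the product over $t$ of the representations $Z(\sum_{b\in B_t}[b-m+1,b])$.
Each of them is a product of ladder representations on distinct cuspidal lines.
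By \cite{KL}, the constituents of a maximal Jacquet module of a ladder representation are obtained by cutting each segment into an initial and a final part,
possibly empty, at pairwise distinct points. The initial parts go to the first factor.
By the geometric lemma, the supercuspidal supports of $\rho_1\abs{\det}^m$ and $\rho_2^\vee$ are therefore
\[
\sum_t\sum_{b\in B_t}[b+1,c_t(b)]\qquad\text{and}\qquad\sum_t\sum_{b\in B_t}[c'_t(b)+1,b],
\]
where $c'_t(b)\le b\le c_t(b)$ and the maps $c_t$, $c'_t$ are injective. Comparing endpoints, the multiset of all the $c_t(b)$ and $c'_t(b)$
is twice the multiset of all the $b$. Hence
\[
\sum_t\sum_{b\in B_t}\bigl(f(c_t(b))+f(c'_t(b))\bigr)=2\sum_t\sum_{b\in B_t}f(b).
\]
Among all sets of its cardinality, $B_t$ is the only one on which the sum of $f$ is maximal. So $c_t(B_t)=B_t$ for all $t$.
As $c_t(b)\ge b$, we get $c_t(b)=b$. Thus $p=0$, a contradiction.
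\end{proof}

\end{document}
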